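\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cV{\mathcal{V}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cI{\mathcal{I}}
\newcommand\cR{\mathcal{R}}
\newcommand\tmix{t_{\rm mix}}
\newcommand\norm[1]{\|#1\|}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{On the systematic scan Gibbs sampler as a Kaczmarz iteration:
entropy contraction and optimal mixing in every order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gibbs sampler that visits its $N$ sites in a prescribed order is analysed as
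a Kaczmarz iteration. We prove that it mixes in $O(\log N)$ cycles, whatever the
order, for spectrally independent spin systems with bounded degree and bounded
marginals, for the hard-core model below the uniqueness threshold on graphs of
arbitrary degree, and for the Sherrington-Kirkpatrick model with $\beta<1/4$.
For strongly log-concave densities with condition number $\kappa$, each cycle
contracts the relative entropy by the factor $1-1/(1+(N-1)\kappa)$, and this rate
is sharp up to an absolute constant.
\end{abstract}

\noindent{\small{\bf Keywords.} Gibbs sampler; Systematic scan; Kaczmarz method;
Relative entropy; Mixing time.}
\medskip

\noindent{\small{\bf AMS Classification:} 60J22, 65C05, 82B20.}

% --------------------------------------------------------------------
\section{Introduction}\label{sec:intro}

This article establishes optimal convergence rates for the Gibbs sampler with a
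deterministic order of updates, for several central classes of distributions.

The \textit{sampling problem} under consideration is to draw approximately from a
probability measure $\pi$ on $\Omega=\Omega_0\times\dots\times\Omega_{N-1}$,
$N\ge2$. The factors are finite sets or Euclidean spaces, and their indices are
called sites. An update at site $i$ redraws $x_i$ from its conditional law given
the other coordinates. If the current state has density $f$ with respect to $\pi$,
the new state has density $E_if:=\E_\pi[f\mid x_j,\ j\ne i]$. When the updates are
irreducible, the target $f=1$ is the only density that solves the system
\begin{equation}\label{eq:system}
E_if\ =\ f\,,\qquad i=0,\dots,N-1\,.
\end{equation}

Most of the theory concerns the \textit{random scan}, or Glauber dynamics, in
which the site is chosen uniformly at each step. Entropy inequalities show that it
mixes in $O(N\log N)$ updates for spectrally independent systems of bounded degree
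\cite{ALO,CLV}, for the hard-core and Ising models up to the uniqueness threshold
\cite{CFYZ,CE}, and for spin glasses at high temperature \cite{AJKPV,AKV}. Its
sharp rate of entropy contraction for strongly log-concave densities was found in
\cite{ALZ}.

Implementations commonly use the \textit{systematic scan} instead, which is the
iteration
\begin{equation}\label{eq:scan}
f_{k+1}\ =\ E_{[k]}f_k\,,\qquad [k]:=k \bmod N\,.
\end{equation}
Since each $E_i$ is an orthogonal projection in $L^2(\pi)$, this is Kaczmarz's
method for \eqref{eq:system}. One pass through the sites is a {\em cycle}. For
finite $\Omega$ we write $\tmix$ for the least number of cycles after which the
law of the state is within total variation distance $1/4$ of $\pi$, from every
initial state. The sites may be labelled arbitrarily, so \eqref{eq:scan} covers
every order.

Whether the systematic scan is as fast as the random scan is a long-standing
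question; see \cite{DGJ06} and the open problems in \cite{LP}. For general $\pi$
it is not \cite{HDMR,RR}. The general comparison theorems \cite{CLM,GM} concern
spectral gaps and necessarily lose a power of $N$. The problem is therefore to
decide whether the optimal results quoted above survive for \eqref{eq:scan}. To
our knowledge, the bound $\tmix=O(\log N)$ has been available in three general
situations: under Dobrushin type conditions \cite{DGJ08,Hay}; for the even-odd
order on bipartite graphs \cite{BCPSV,BCCPSV} (see also \cite{GKZ}); and for
monotone systems, where Blanca and Zhang \cite{BZ}, improving on \cite{BCSV},
obtain $O(\Delta^c\log N)$ cycles for maximal degree $\Delta$ under spectral
independence. For log-concave densities, polynomial bounds for \eqref{eq:scan} were
derived by conductance arguments in \cite{GDK}.

Our approach comes from the convergence proof for the
Levenberg-Marquardt-Kaczmarz method by Baumeister, Kaltenbacher and Leit\~ao
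\cite[Theorem~3.2]{BKL}; related arguments appear in \cite{HLS,BT}. There, the
residual of the $i$-th equation at the end of a cycle is bounded by its value when
that equation was treated, plus a multiple of the later steps of the cycle. The
squared steps, in turn, are bounded by the decrease of the error. We carry this
out with the relative entropy as the error, and charge each later step only
according to its interaction with site $i$. The outcome is a {\em cycle estimate}
\begin{equation}\label{eq:cycle}
\cR(f_N)\ \le\ K\,(\Ent f_0-\Ent f_N)\,,
\end{equation}
in which $\cR$ is a residual of the whole system \eqref{eq:system}. We choose for
$\cR$ the functionals that occur in the entropy inequalities of the random scan
theory. Thus \eqref{eq:cycle} transfers these inequalities to the systematic scan,
with no need for monotonicity of the model, a special order, or Dobrushin's
condition.
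\medskip

Section~\ref{sec:basic} contains the assumptions and shows how \eqref{eq:cycle}
yields a rate of convergence. The cycle estimate is proved for sparse or summable
interactions in Section~\ref{sec:local}, and for Ising models and log-concave
densities with dense interactions in Section~\ref{sec:dense}. In
Section~\ref{sec:models} we derive the results announced in the abstract and
discuss their sharpness. Section~\ref{sec:concl} closes with a summary and the
limits of the analysis.

% --------------------------------------------------------------------
\section{Assumptions and basic results}\label{sec:basic}

We work under one of four alternative assumptions on $\pi$.
\medskip

\noindent(A1) \ $\Omega$ is finite, and there is a graph on the sites, of maximal
degree at most $\Delta$, such that $x_i$ and $x_k$ are conditionally independent
given the other coordinates whenever $i\ne k$ are not adjacent. This holds for
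every spin system with nearest neighbour interactions on that graph, hard
constraints included.
\medskip

\noindent(A2) \ $\Omega$ is finite, and there are numbers
$\eta_{ik}=\eta_{ki}\in[0,1/3]$, $i\neq k$, such that every conditional law $\rho$
of $(x_i,x_k)$ given the other coordinates satisfies
\begin{equation}\label{eq:A2}
\rho\ \le\ (1+\eta_{ik})\,\rho_i\otimes\rho_k\,,
\end{equation}
where $\rho_i,\rho_k$ are its marginals. We put
$s:=\max_i\sum_{k\ne i}\eta_{ik}$. This number is not required to be small.
\medskip

\noindent(A3) \ $\Omega=\{-1,1\}^N$ and
$\pi(x)\propto\exp(\frac12\langle x,Jx\rangle+\langle h,x\rangle)$, where
$h\in\R^N$ and $J$ is symmetric with zero diagonal. We put
$r:=\max_i\sum_kJ_{ik}^2$ and denote by $J^+$ the upper triangular part of $J$.
\medskip

\noindent(A4) \ $\Omega_i=\R^{n_i}$ and $\pi(dx)=e^{-U(x)}dx$, where $U$ is convex
with Lipschitz gradient. For $1\le k\le N-1$, the constant $L_k>0$ is such that
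\begin{equation}\label{eq:A4}
U(z+w)\ \le\ U(z)+\langle\nabla U(z),w\rangle+\tfrac12L_k|w|^2
\end{equation}
for all $z$ and all $w$ with $w_k=\dots=w_{N-1}=0$.
\medskip

The symbol $\E$ without subscript refers to $\pi$. We write $\norm{\cdot}$ for the
norm of $L^2(\pi)$ and for the spectral norm of a matrix, and $\KL$ for the
relative entropy of two measures. For $f\ge0$ let
$\Ent f:=\E[f\log f]-\E f\log\E f$. On a finite $\Omega$, functions are defined on
the support of $\pi$. The residual of the $i$-th equation can be measured by
$$
V_i(f):=\norm{\sqrt f-E_i\sqrt f}^2,\quad
H_i(f):=\Ent f-\Ent E_if,\quad
M_i(f):=\E[(f-E_if)\log f]\,.
$$
The sums over $i$ are denoted by $\cV$, $\cH$ and $\cM$. Under (A4) we use
$\cI(f):=\E[|\nabla f|^2/f]$, for positive Lipschitz functions $f$. We say that
$\cR\in\{\cV,\cH,\cM,\cI\}$ {\em controls the entropy with constant $C$} if
\begin{equation}\label{eq:control}
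\Ent f\ \le\ C\,\cR(f)\qquad\text{for all such } f\,.
\end{equation}
In the four cases, \eqref{eq:control} is the logarithmic Sobolev inequality of the
Glauber dynamics, approximate tensorization of entropy, the modified logarithmic
Sobolev inequality, and the classical logarithmic Sobolev inequality.

We first collect some elementary properties of the residuals.

\begin{lemma}\label{lem:basic}
Let $\Omega$ be finite and $f\ge0$. In a) and b) the minima are over all $g\ge0$
with $E_ig=g$.

\noindent a) \ $H_i(f)=\min_g\E[f\log(f/g)-f+g]$, and the minimum is attained at
$g=E_if$.

\noindent b) \ $V_i(f)=\min_g\norm{\sqrt f-\sqrt g}^2\le
\norm{\sqrt f-\sqrt{E_if}}^2\le H_i(f)$.

\noindent c) \ $\norm{\sqrt{E_kf}-\sqrt{E_kg}}\le\norm{\sqrt f-\sqrt g}$ for all
$g\ge0$.

\noindent d) \ If all nonzero conditional probabilities of $x_i$ given the other
coordinates are at least $b$, then $H_i(f)\le(2+\log(1/b))\,V_i(f)$.
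\end{lemma}
\begin{proof}
The expression in a) equals $H_i(f)+\E[E_if\log(E_if/g)-E_if+g]$, and the last
term is nonnegative. The identity in b) holds because $E_i$ is an orthogonal
projection that preserves positivity. The last inequality in b) follows from a)
and $u\log(u/v)-u+v\ge(\sqrt u-\sqrt v)^2$. Part c) follows from
$E_k\sqrt{fg}\le\sqrt{E_kf\,E_kg}$. For d), apply to each conditional law the
inequality $\Ent(g^2)\le\Ent((g-\E g)^2)+2\Var g$ of Rothaus \cite{Rot} with
$g=\sqrt f$, and note that $\Ent u\le\log(1/b)\,\E u$ for $u\ge 0$ under such a
law.
\end{proof}

The next result reduces the convergence analysis to the proof of
\eqref{eq:cycle}. Throughout, $d_k:=H_{[k]}(f_k)$ measures the size of the $k$-th
step.

\begin{propo}[Monotonicity]\label{prop:monot}
Let $f_0$ be a density of finite entropy. Then $\Ent f_k$ is nonincreasing and
\begin{equation}\label{eq:telescope}
\textstyle\sum_{k=0}^{N-1}d_k\ =\ \Ent f_0-\Ent f_N\,.
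\end{equation}
If $\cR$ satisfies \eqref{eq:control}, and \eqref{eq:cycle} holds for every
initial density, then
\begin{equation}\label{eq:contr}
\Ent f_{lN}\ \le\ \Big(1-\frac1{1+CK}\Big)^l\,\Ent f_0\,,\qquad l=0,1,\dots
\end{equation}
If moreover $\Omega$ is finite and the smallest positive mass of $\pi$ is
$\pi_{\min}<1$, then
\begin{equation}\label{eq:tmix}
\tmix\ \le\ 1+(1+CK)\,\log\big(8\log(1/\pi_{\min})\big)\,.
\end{equation}
\end{propo}
\begin{proof}
By definition $d_k=\Ent f_k-\Ent f_{k+1}$, which is nonnegative by Jensen's
inequality. From \eqref{eq:control} and \eqref{eq:cycle} we get
$\Ent f_N\le CK(\Ent f_0-\Ent f_N)$, and \eqref{eq:contr} follows by induction.
Finally $\Ent f_0\le\log(1/\pi_{\min})$, and by Pinsker's inequality an entropy of
at most $1/8$ implies a total variation distance of at most $1/4$.
\end{proof}

\begin{remark}
The argument treats each cycle separately. If one constant $K$ serves for all
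orders, the order may therefore change from cycle to cycle. By convexity of the
entropy it may also be drawn at random, independently of the chain.
\end{remark}

% --------------------------------------------------------------------
\section{Convergence for sparse or summable interactions}\label{sec:local}

The $i$-th equation is solved exactly by $f_{i+1}$. In this section we follow its
residual through the remaining steps $k=i+1,\dots,N-1$ of the cycle. Under (A1),
only the neighbours of $i$ can increase it.

\begin{theorem}[Cycle estimate for bounded degree]\label{th:A1}
Under (A1), estimate \eqref{eq:cycle} holds with $\cR=\cV$ and $K=\Delta^2$.
\end{theorem}
\begin{proof}
Fix $i$ and let $i<k\le N-1$. If $k$ is not adjacent to $i$, conditional
independence gives $E_iE_k=E_kE_i$. Hence $E_ig=g$ implies $E_i(E_kg)=E_kg$, and
Lemma~\ref{lem:basic}~b),~c) show that $V_i(f_{k+1})\le V_i(f_k)$. If $k$ is
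adjacent to $i$, written $k\sim i$, the triangle inequality and
Lemma~\ref{lem:basic}~b) give
$$
V_i(f_{k+1})^{1/2}\ \le\ V_i(f_k)^{1/2}+\norm{\sqrt{f_{k+1}}-\sqrt{f_k}}
\ \le\ V_i(f_k)^{1/2}+d_k^{1/2}\,.
$$
Since $V_i(f_{i+1})=0$, we conclude that
$$
V_i(f_N)\ \le\ \Big(\sum_{k>i,\ k\sim i}d_k^{1/2}\Big)^2\ \le\
\Delta\sum_{k\sim i}d_k\,.
$$
In the sum over $i$ each $d_k$ occurs at most $\Delta$ times, and
\eqref{eq:telescope} completes the proof.
\end{proof}

\begin{remark}
With the squared $L^2$ norm in place of the entropy, Theorem~\ref{th:A1} is the
detectability lemma of quantum Hamiltonian complexity \cite{AALV}, in the form
proved in \cite{AAV}. Since the initial $L^2$ norm can be exponentially large,
that version yields only $O(N)$ cycles.
\end{remark}

Theorem~\ref{th:A1} deteriorates with the degree, even if the individual
interactions become weaker. To avoid this we need a quantitative substitute for
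the commutation of $E_i$ and $E_k$. The first half of the following proof is a
one-sided variant of Cesi's quasi-factorization argument \cite{Cesi}. Because
\eqref{eq:A2} imposes no lower bound, hard constraints are allowed.

\begin{lemma}\label{lem:pair}
Under (A2) we have, for $i\ne k$ and $f\ge0$,
\begin{equation}\label{eq:pair}
H_i(E_kf)\ \le\ (1+3\eta_{ik})\,H_i(f)+3\eta_{ik}\,H_k(f)\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta:=\eta_{ik}$ and $\phi(a):=a\log a-a+1\ge0$. We claim that
\begin{equation}\label{eq:young}
-(a-1)(c-1)\ \le\ \phi(a)+\phi(c)\,,\qquad a,c\ge0\,.
\end{equation}
By symmetry it suffices to treat $a>1$ and $c=1-t$ with $0<t\le1$. Young's
inequality $at\le a\log a-a+e^t$ gives $(a-1)t\le\phi(a)+e^t-1-t$, and
$$
e^t-1-t\ =\ \sum_{j\ge2}\frac{t^j}{j!}\ \le\ \sum_{j\ge2}\frac{t^j}{j(j-1)}
\ =\ \phi(1-t)\,.
$$

Let $\rho$ be as in (A2), and let $\nu\ll\rho$ be a probability measure with
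marginals $\nu_i=u\rho_i$ and $\nu_k=v\rho_k$. Put
$B:=\KL(\nu_i|\rho_i)+\KL(\nu_k|\rho_k)$. The measure
$\rho':=(1+\eta)\rho_i\otimes\rho_k-\rho$ is nonnegative and has marginals
$\eta\rho_i$ and $\eta\rho_k$. By \eqref{eq:young},
$$
\int uv\,d\rho-1\ =\ \int(u-1)(v-1)\,d\rho\ =\ -\int(u-1)(v-1)\,d\rho'
\ \le\ \eta B\,.
$$
The variational inequality for the relative entropy now yields
\begin{equation}\label{eq:subadd}
\KL(\nu|\rho)\ \ge\ \int\log(uv)\,d\nu-\log\int uv\,d\rho\ \ge\ (1-\eta)B\,.
\end{equation}

Let $E_{ik}$ be the conditional expectation given the coordinates other than
$x_i,x_k$, and put $T:=\Ent f-\Ent E_{ik}f$. Wherever $E_{ik}f>0$, apply
\eqref{eq:subadd} to $\nu=(f/E_{ik}f)\,\rho$, for which $u=E_kf/E_{ik}f$ and
$v=E_if/E_{ik}f$. Multiplying by $E_{ik}f$ and taking expectations, we find
$$
T\ \ge\ (1-\eta)\,\big[(T-H_k(f))+(T-H_i(f))\big]\,.
$$
As $\eta\le1/3$, this implies
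$$
T\ \le\ \frac{1-\eta}{1-2\eta}\,\big(H_i(f)+H_k(f)\big)\ \le\
(1+3\eta)\big(H_i(f)+H_k(f)\big)\,.
$$
Finally, $\Ent E_iE_kf\ge\Ent E_{ik}f$ by Jensen's inequality. Thus
$H_i(E_kf)\le T-H_k(f)$, which gives \eqref{eq:pair}.
\end{proof}

\begin{theorem}[Cycle estimate for arbitrary degree]\label{th:A2}
Under (A2), estimate \eqref{eq:cycle} holds with $\cR=\cH$ and $K=3s\,e^{3s}$.
\end{theorem}
\begin{proof}
For $i<k\le N-1$, Lemma~\ref{lem:pair} reads
$H_i(f_{k+1})\le(1+3\eta_{ik})H_i(f_k)+3\eta_{ik}d_k$. Since $H_i(f_{i+1})=0$ and
$\prod_{k>i}(1+3\eta_{ik})\le e^{3s}$, we obtain
$$
H_i(f_N)\ \le\ 3e^{3s}\sum_{k>i}\eta_{ik}\,d_k\,.
$$
Sum over $i$, and use the symmetry of $(\eta_{ik})$ and \eqref{eq:telescope}.
\end{proof}

For small $s$, Lemma~\ref{lem:pair} also supplies \eqref{eq:control}, a fact
needed in Section~\ref{sec:hardcore}. A result of this kind for soft interactions
was proved by a related argument in \cite{CMT}.

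\begin{lemma}\label{lem:small}
Assume (A2) with $s<1/6$, and that the only solutions of \eqref{eq:system} are the
constants. Then $\cH$ controls the entropy with constant $(1-6s)^{-1}$.
\end{lemma}
\begin{proof}
Since $H_k(E_kf)=0$, summing \eqref{eq:pair} over all $i\ne k$ gives
$\sum_k\cH(E_kf)\le(N-1+6s)\,\cH(f)$. By homogeneity let $f$ be a density. Let
$g_t$ be the result of applying to $f$ a sequence of $t$ operators $E_k$ with
independent uniform indices, and let a bar denote the average over the indices.
Then
$$
\overline{\Ent g_t}-\overline{\Ent g_{t+1}}\ =\ \frac1N\,\overline{\cH(g_t)}
\ \le\ \frac1N\Big(1-\frac{1-6s}N\Big)^t\,\cH(f)\,.
$$
The nonnegative operator $N^{-1}\sum_kE_k$ has norm $q<1$ on the finite
dimensional space of functions with mean zero. Hence
$\overline{\Ent g_t}\le\overline{\norm{g_t-1}^2}\le q^t\norm{f-1}^2\to0$, and
summation over $t$ proves the claim.
\end{proof}

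% --------------------------------------------------------------------
\section{Convergence for dense interactions}\label{sec:dense}

In a mean field spin glass the sum $\sum_k|J_{ik}|$ is of order $\sqrt N$, so the
effects of the later steps on the $i$-th residual must be added with their signs.
To do this we represent a whole cycle at once. Differentiating through iterated
conditional expectations is familiar from proofs of logarithmic Sobolev
inequalities \cite{SZ}. Here the derivative is bounded by the loss of entropy,
rather than by a derivative of $f_0$.

Write $y_{<k}=(y_0,\dots,y_{k-1})$ and $x_{>k}=(x_{k+1},\dots,x_{N-1})$, and let
$\pi_k$ be the conditional law of the $k$-th coordinate given the others. Define
$$
Q_y(dx)\ :=\ \prod_{k=0}^{N-1}\pi_k(dx_k\mid y_{<k},x_{>k})\,.
$$
This is the law of the state after a cycle started at $y$ and run in the reverse
order $k=N-1,\dots,0$.

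\begin{lemma}\label{lem:reverse}
Assume (A3), or assume (A4) and that $\log f_0$ is bounded. Then
$f_N(y)=\int f_0\,dQ_y>0$, and the probability measures $\nu_y:=f_0\,Q_y/f_N(y)$
satisfy
\begin{equation}\label{eq:reverse}
\int f_N(y)\,\KL(\nu_y|Q_y)\,\pi(dy)\ =\ \Ent f_0-\Ent f_N\,.
\end{equation}
\end{lemma}
\begin{proof}
Writing out the operators from left to right shows that
$(E_{N-1}\cdots E_0g)(y)=\int g\,dQ_y$ for bounded $g$. This gives the formula for
$f_N$, and also $\int Q_y\,\pi(dy)=\pi$. Positivity is clear under (A4), and under
(A3) it holds because $Q_y$ charges every point. The integrand in
\eqref{eq:reverse} equals $\int f_0\log f_0\,dQ_y-f_N(y)\log f_N(y)$, whence the
claim.
\end{proof}

\begin{theorem}[Cycle estimate for Ising models]\label{th:A3}
Under (A3), estimate \eqref{eq:cycle} holds with $\cR=\cM$ and
$$
K\ =\ 8\,e^{4r}\big(\norm{J^+}+2r\,e^{4\sqrt r}\big)^2\,.
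$$
\end{theorem}
\begin{proof}
Let $y^i$ denote $y$ with the sign of $y_i$ reversed, and let $f>0$. The pair
$\{y,y^i\}$ contributes to $M_i(f)$ the amount
$$
\frac{\pi(y)\pi(y^i)}{\pi(y)+\pi(y^i)}\,\big(f(y)-f(y^i)\big)\log\frac{f(y)}{f(y^i)}\,.
$$
Label the pair so that $f(y)\ge f(y^i)$, and use $1-t\le\log(1/t)$. This gives
$$
\cM(f)\ \le\ \sum_y\pi(y)f(y)\sum_i\Big(\log\frac{f(y)}{f(y^i)}\Big)_+^2\,.
$$
By \eqref{eq:reverse} it suffices to prove, for each fixed $y$, that
\begin{equation}\label{eq:pointwise}
\sum_i\Big(\log\frac{f_N(y)}{f_N(y^i)}\Big)_+^2\ \le\ K\,\KL(\nu|Q_y)\,,
\qquad \nu:=\nu_y\,.
\end{equation}

Given $x_{>k}$, the spin $x_k$ has under $Q_y$ the mean
$$
m_k\ =\ \tanh\Big(h_k+\sum_{j<k}J_{kj}y_j+\sum_{j>k}J_{kj}x_j\Big)\,.
$$
Let $m_k+u_k$ be its conditional mean under $\nu$, with $u_k:=0$ if $x_{>k}$ has
$\nu$-probability zero. Both $m_k$ and $u_k$ are functions of $x_{>k}$, and $u_k$
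plays the role of the $k$-th step. The chain rule for the relative entropy and
Pinsker's inequality give
\begin{equation}\label{eq:steps}
\E_\nu|u|^2\ =\ \sum_k\E_\nu u_k^2\ \le\ 2\,\KL(\nu|Q_y)\,.
\end{equation}

Let $\Lambda(a,m):=\log(\cosh a+m\sinh a)$ be the logarithmic moment generating
function of a spin with mean $m$. Replacing $y$ by $y^i$ changes the field at each
site $k>i$ by $a_{ik}:=-2y_iJ_{ik}$, and leaves the other factors of $Q_y$
unchanged. Therefore
$$
\frac{Q_{y^i}(x)}{Q_y(x)}\ =\ \prod_{k>i}e^{a_{ik}x_k-\Lambda(a_{ik},m_k)}
\ =\ Z_i\,e^{S_i}\,,
$$
where
$$
Z_i:=\prod_{k>i}e^{a_{ik}x_k-\Lambda(a_{ik},m_k+u_k)}\,,\qquad
S_i:=\sum_{k>i}\big[\Lambda(a_{ik},m_k+u_k)-\Lambda(a_{ik},m_k)\big]\,.
$$
Under $\nu$ and given $x_{>k}$, the $k$-th factor of $Z_i$ has mean one. With
$a=a_{ik}$ and $m=m_k+u_k$, its second moment is
$e^{\Lambda(2a,m)-2\Lambda(a,m)}\le e^{a^2}$, because $\Lambda(0,m)=0$ and
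$\partial_a^2\Lambda\le1$. Integrating out $x_{i+1},x_{i+2},\dots$ in turn, we
obtain $\E_\nu Z_i=1$ and $\E_\nu Z_i^2\le e^{4r}$. Jensen's inequality for the
probability measure $Z_i\nu$, followed by the Cauchy-Schwarz inequality, now gives
\begin{equation}\label{eq:jensen}
\log\frac{f_N(y^i)}{f_N(y)}\ =\ \log\E_\nu[Z_ie^{S_i}]\ \ge\ \E_\nu[Z_iS_i]
\ \ge\ -e^{2r}\,(\E_\nu S_i^2)^{1/2}\,.
\end{equation}

It remains to estimate $S_i$. For $|m|\le1$ the derivative
$\partial_m\Lambda(a,m)=\tanh a/(1+m\tanh a)$ lies between $(1-e^{-2a})/2$ and
$(e^{2a}-1)/2$. Hence $|\partial_m\Lambda(a,m)-a|\le a^2e^{2|a|}$. As
$|a_{ik}|\le2\sqrt r$, it follows that
$$
|S_i|\ \le\ 2\,\Big|\sum_{k>i}J_{ik}u_k\Big|+4e^{4\sqrt r}\sum_kJ_{ik}^2|u_k|\,.
$$
The symmetric matrix $(J_{ik}^2)$ has row sums at most $r$, hence norm at most
$r$. Consequently $\sum_iS_i^2\le4(\norm{J^+}+2re^{4\sqrt r})^2|u|^2$. Together
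with \eqref{eq:jensen} and \eqref{eq:steps}, this proves \eqref{eq:pointwise}.
\end{proof}

In the continuous case the differences become derivatives, and convexity takes the
place of the explicit formulas.

\begin{theorem}[Cycle estimate for log-concave densities]\label{th:A4}
Assume (A4) and let $\sigma^2:=L_1+\dots+L_{N-1}$. If $\log f_0$ is bounded, then
\eqref{eq:cycle} holds with $\cR=\cI$ and $K=2\sigma^2$. If $\cI$ controls the
entropy with constant $C$, then \eqref{eq:contr} holds with this $K$ for every
density $f_0$ of finite entropy.
\end{theorem}
\begin{proof}
Let $W_k(z):=-\log\int e^{-U(z)}dz_k$, viewed as a function on $\Omega$ that does
not depend on $z_k$. An integrable log-concave function decays exponentially, and
$\nabla U$ grows at most linearly. Hence $W_k$ is finite and continuously
differentiable. It is convex by Pr\'ekopa's theorem \cite{Pre}, which states that
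marginals of log-concave functions are log-concave. With
$z^k:=(y_{<k},x_k,x_{>k})$, the Lebesgue density of $Q_y$ is
$$
q_y(x)\ =\ \exp\sum_k\big[W_k(z^k)-U(z^k)\big]\,.
$$

Fix $v\in\Omega$ and put $v^k:=(v_{<k},0,\dots,0)$. Then
$$
\langle\nabla_y\log q_y(x),v\rangle\ =\ \sum_{k=1}^{N-1}\xi_k\,,\qquad
\xi_k:=\langle\nabla W_k(z^k)-\nabla U(z^k),v^k\rangle\,.
$$
Convexity of $W_k$ and \eqref{eq:A4} imply
$$
\xi_k\ \le\ (W_k-U)(z^k+v^k)-(W_k-U)(z^k)+\tfrac12L_k|v|^2\,.
$$
Both $e^{(W_k-U)(z^k)}$ and $e^{(W_k-U)(z^k+v^k)}$ are probability densities in
$x_k$, and the first is the conditional density under $Q_y$ given $x_{>k}$. Thus
$\E_{Q_y}[e^{\xi_k}\mid x_{>k}]\le e^{L_k|v|^2/2}$. Since $\xi_k$ does not depend
on $x_{<k}$, we may integrate out $x_0,x_1,\dots$ in turn to get
\begin{equation}\label{eq:subgauss}
\E_{Q_y}\exp\langle\nabla_y\log q_y,v\rangle\ \le\ e^{\sigma^2|v|^2/2}
\qquad\text{for all }v\,.
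\end{equation}

In particular $\int|\nabla_yq_y|\,dx$ is bounded uniformly in $y$. Let $\log f_0$
be bounded and put $\Gamma(y):=\int f_0\nabla_yq_y\,dx$. By Fubini's theorem,
$f_N(y+v)-f_N(y)=\int_0^1\langle\Gamma(y+tv),v\rangle\,dt$. Hence $f_N$ is
Lipschitz and $\nabla\log f_N(y)=\E_{\nu_y}\nabla_y\log q_y$ for almost every $y$.
The variational inequality for the relative entropy and \eqref{eq:subgauss} give
$$
\langle\nabla\log f_N(y),v\rangle\ \le\ \KL(\nu_y|Q_y)+\tfrac12\sigma^2|v|^2\,.
$$
Choosing $v=\sigma^{-2}\nabla\log f_N(y)$, we obtain
$|\nabla\log f_N(y)|^2\le2\sigma^2\KL(\nu_y|Q_y)$. The first assertion now follows
from \eqref{eq:reverse}.

As in Proposition~\ref{prop:monot}, this yields \eqref{eq:contr} with $l=1$ for
such $f_0$. A general $f_0$ is approximated by the normalizations of
$\min\{f_0,j\}+1/j$, $j\to\infty$. These converge to $f_0$ in $L^1(\pi)$, and
their entropies converge to $\Ent f_0$ by dominated convergence. Since the $E_i$
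are continuous and $\Ent$ is lower semicontinuous on $L^1(\pi)$, the case $l=1$
holds for $f_0$. Induction on $l$ completes the proof.
\end{proof}

% --------------------------------------------------------------------
\section{Model problems}\label{sec:models}

We now combine the cycle estimates with known instances of \eqref{eq:control}. All
upper bounds in this section hold for every order of the sites.

\subsection{Spectrally independent spin systems}

Consider a spin system with finitely many spin values and nearest neighbour
interactions on a graph. A pinning is a conditioning on the spins of some set of
sites that has positive probability. The system is called {\em totally connected}
if the single site updates are irreducible under every pinning. It is {\em
$b$-marginally bounded} if, under every pinning, all nonzero single site marginals
are at least $b$. It is {\em $\gamma$-spectrally independent} \cite{ALO,CLV} if,
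under every pinning, the largest eigenvalue of the influence matrix is at most
$\gamma$. The entries of this matrix are $\pi(x_k=c\mid x_i=a)-\pi(x_k=c)$ for
$i\ne k$, and zero for $i=k$.

\begin{corol}\label{cor:si}
For totally connected, $b$-marginally bounded and $\gamma$-spectrally independent
spin systems on graphs of maximal degree at most $\Delta$, we have
$\tmix=O(\log N)$ as $N\to\infty$. The constant depends only on $\Delta$, $b$ and
$\gamma$.
\end{corol}
\begin{proof}
Chen, Liu and Vigoda \cite{CLV} prove that under these hypotheses $\cH$ controls
the entropy with a constant $C(\Delta,b,\gamma)$, for all $N$ that are large in
terms of $\Delta,b,\gamma$. By Lemma~\ref{lem:basic}~d) the same is true of $\cV$.
Apply Theorem~\ref{th:A1} and \eqref{eq:tmix}, with $\pi_{\min}\ge b^N$.
\end{proof}

For example, proper $q$-colourings satisfy the hypotheses for fixed $\Delta\ge3$
and $q\ge11\Delta/6$ \cite{BCCPSV,Liu}. They do not form a monotone system, and
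Dobrushin's condition requires $q>2\Delta$.

\subsection{The hard-core model}\label{sec:hardcore}

Here $\pi$ is the law of a random independent set $X$ of a graph of maximal degree
at most $\Delta\ge3$, with $\pi(X)\propto\lambda^{|X|}$. The uniqueness threshold
is $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta\sim e/\Delta$,
whereas Dobrushin's condition requires $\lambda<1/(\Delta-1)$.

We use the entropy factorization for the field dynamics, proved in \cite{CFYZ}
under the name magnetized block factorization, and in \cite{CE} as conservation of
entropy under negative fields. Let $\delta,\theta\in(0,1)$ and
$\lambda\le(1-\delta)\lambda_c(\Delta)$. Let $Y$ be obtained from $X$ by deleting
each element independently with probability $\theta$, and let $\pi^Y$ be the
conditional law of $X$ given $Y$. Then
\begin{equation}\label{eq:field}
\Ent f\ \le\ C(\delta,\theta)\ \E_Y\big[\Ent_{\pi^Y}f\big]
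\qquad\text{for all }f\ge0\,,
\end{equation}
where the constant depends on $\delta$ and $\theta$ only.

\begin{corol}\label{cor:hardcore}
For each $\delta\in(0,1)$ there is $c=c(\delta)>0$ such that, for every
$\Delta\ge3$, every graph of maximal degree at most $\Delta$ and every
$0<\lambda\le(1-\delta)\lambda_c(\Delta)$,
$$
\Ent f_N\ \le\ (1-c)\Ent f_0\qquad\text{and}\qquad\tmix\ \le\ c^{-1}\log N\,.
$$
\end{corol}
\begin{proof}
Note that $\lambda\Delta\le\frac{\Delta}{\Delta-2}(1+\frac1{\Delta-2})^{\Delta-1}
\le12$, and in particular $\lambda\le4$. The conditional law of two sites is a
product measure, unless they are adjacent and neither has another occupied
neighbour. In that case it is proportional to $(1,\lambda,\lambda,0)$, and its
largest density with respect to the product of its marginals is
$(1+2\lambda)/(1+\lambda)$. So for $\lambda\le1/2$, (A2) holds with
$\eta_{ik}=\lambda/(1+\lambda)$ on edges, $\eta_{ik}=0$ otherwise, and
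$s\le\lambda\Delta$.

Take $\theta=1/144$. Under $\pi^Y$ the sites of $Y$ and their neighbours are
frozen, and the other sites follow the hard-core law with parameter
$\theta\lambda$. This measure is irreducible under single site updates and
satisfies (A2) with $s\le1/12$. Lemma~\ref{lem:small} gives
$\Ent_{\pi^Y}f\le2\sum_iH_i^Y(f)$, where $H_i^Y$ is defined with respect to
$\pi^Y$. Apply Lemma~\ref{lem:basic}~a) to $\pi^Y$ with the test function
$g=E_if$, and average over $Y$. This shows $\E_YH_i^Y(f)\le H_i(f)$. By
\eqref{eq:field}, $\cH$ therefore controls the entropy with constant
$2C(\delta,1/144)$.

If $\lambda\le1/2$, Theorem~\ref{th:A2} gives \eqref{eq:cycle} with an absolute
constant $K$. If $\lambda>1/2$, then $\Delta<24$, and the same follows from
Theorem~\ref{th:A1} and Lemma~\ref{lem:basic}~d) with $b=1/5$.
Proposition~\ref{prop:monot} yields the contraction.

For $\lambda\ge1/(4N)$ we have $\pi_{\min}\ge(20N)^{-N}$, so \eqref{eq:tmix} gives
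the bound on $\tmix$. For $\lambda<1/(4N)$, the state after one cycle is empty
with probability at least $3/4$, from any initial law and hence also under $\pi$.
In this case $\tmix\le1$.
\end{proof}

\begin{remark}
The order $\log N$ in Corollaries~\ref{cor:si} and~\ref{cor:hardcore} cannot be
improved. Take $N/2$ disjoint edges, fix $\lambda$, put $p=\lambda/(1+\lambda)$
and start from the empty set. After $l$ cycles, the occupation probability of the
later endpoint of each edge differs from its limit by $p^{2l}\lambda/(1+2\lambda)$.
The edges evolve independently, so by Chebyshev's inequality mixing requires
$p^{2l}=O(N^{-1/2})$.
\end{remark}

\subsection{Ising models and spin glasses}

Under (A3) we use two known instances of \eqref{eq:control} for $\cM$, both valid
for all $h$. If $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta$, it holds with
$C=1/\delta$ \cite{AJKPV}. If $J$ is $\beta$ times the adjacency matrix of a graph
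of maximal degree at most $\Delta\ge3$, and $(\Delta-1)\tanh|\beta|\le1-\delta$,
it holds with a constant depending only on $\delta$ \cite{CE}.

\begin{corol}\label{cor:ising}
Assume (A3). The following bounds are uniform in $h$ and in the order.

\noindent a) \ If $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta$, then
$\tmix=O(\delta^{-1}\log^3N)$.

\noindent b) \ For the Ising model on a graph with
$(\Delta-1)\tanh|\beta|\le1-\delta$, we have $\tmix=O(\log N)$, with a constant
depending on $\delta$ but not on $\Delta$.

\noindent c) \ Let $J_{ik}=\beta N^{-1/2}g_{ik}$ for $i<k$, with independent
standard Gaussian variables $g_{ik}$ and $0<\beta<1/4$. With probability tending
to one, $\tmix\le C(\beta)\log N$ for all $N!$ orders simultaneously.
\end{corol}
\begin{proof}
If the chain starts at $x$, then $f_N(y)=Q_y(x)/\pi(x)$. As the other coordinates
vary, $\pi_k(x_k\mid\cdot)$ changes by a factor of at most
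$\exp(4\sum_j|J_{kj}|)$, and $\pi(x_k\mid x_{>k})$ is an average of its values.
Hence $\Ent f_N\le\max\log f_N\le4N^{3/2}r^{1/2}$. Applying \eqref{eq:contr} from
the second cycle on, we get
$$
\tmix\ \le\ 2+(1+CK)\log\big(1+32N^{3/2}r^{1/2}\big)\,,
$$
with $K$ from Theorem~\ref{th:A3}. Since $r\le\norm J^2$, it remains to bound
$\norm J$ and $\norm{J^+}$. In b) both norms are at most $|\beta|\Delta\le2$.

For a) and c), halve the ordered list of sites repeatedly. At level
$l=1,\dots,\lceil\log_2N\rceil$, each part is split into a first half $A$ and a
second half $B$, of sizes at most $m_l:=\lceil2^{-l}N\rceil$. The matrix $J^+$ is
the sum of all the blocks $J_{A\times B}$, and the blocks of one level have
disjoint rows and disjoint columns. Therefore
\begin{equation}\label{eq:dyadic}
\norm{J^+}\ \le\ \sum_l\max\big\{\norm{J_{A\times B}}:\ A\cap B=\emptyset,\
|A|,|B|\le m_l\big\}\,,
\end{equation}
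and the right hand side does not depend on the order. In a) we have
$\norm J\le1$, because $J$ has trace zero. So $\norm{J^+}\le\lceil\log_2N\rceil$.

In c) the extreme eigenvalues of $J$ tend to $\pm2\beta$ in probability. Thus the
hypothesis of a) holds with $\delta=(1-4\beta)/2$, with probability tending to
one. A standard Gaussian matrix with at most $m$ rows and columns has norm larger
than $2\sqrt m+t$ with probability at most $e^{-t^2/2}$ \cite{DS}. At level $l$
there are at most $(eN/m_l)^{2m_l}$ pairs $(A,B)$. Choose
$t_l^2=4m_l\log(eN/m_l)+4\log N$. Outside an event of probability
$\lceil\log_2N\rceil N^{-2}$, the right hand side of \eqref{eq:dyadic} is at most
$\beta N^{-1/2}\sum_l(2\sqrt{m_l}+t_l)$. This is $O(1)$, since
$2^{-l}N\le m_l\le2^{1-l}N$.
\end{proof}

The restriction $\beta<1/4$ is needed only for \eqref{eq:control}, since $K$
remains bounded for every fixed $\beta$. Any extension of \eqref{eq:control} to
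lower temperatures, such as the one in \cite{AKV}, extends part c) as well.

\subsection{Strongly log-concave densities}

If $U$ is $\alpha$-strongly convex, then $\cI$ controls the entropy with constant
$1/(2\alpha)$ by the Bakry-\'Emery theorem \cite{BE}.

\begin{corol}\label{cor:logconcave}
Assume (A4) and let $U$ be $\alpha$-strongly convex.

\noindent a) \ If $\nabla U$ is $L$-Lipschitz and $\kappa:=L/\alpha$, then
$$
\Ent f_N\ \le\ \Big(1-\frac1{1+(N-1)\kappa}\Big)\Ent f_0\,.
$$
b) \ If the blocks are scaled so that each $\nabla_{x_i}U$ is $1$-Lipschitz in
$x_i$, then $(N-1)\kappa$ may be replaced by $N(N-1)/(2\alpha)$.
\end{corol}
\begin{proof}
Apply Theorem~\ref{th:A4}, for which $CK=\sigma^2/\alpha$. In a) take $L_k=L$. In
b) one may take $L_k=k$. Indeed, write the vector in \eqref{eq:A4} as
$w=\sum_{j<k}\hat w_j$, with $\hat w_j$ supported on block $j$. Convexity gives
$$
U(z+w)\ \le\ \frac1k\sum_{j<k}U(z+k\hat w_j)\ \le\
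U(z)+\langle\nabla U(z),w\rangle+\frac k2|w|^2\,. \qedhere
$$
\end{proof}

\begin{remark}
In the setting of b), the random scan contracts the entropy by $1-\alpha/N$ per
update \cite{ALZ}. The additional factor of order $N^2$ for the systematic scan is
unavoidable, as the matrix used by Sun and Ye \cite{SY} for coordinate descent
shows. Let $U(x)=\frac12\langle x,Ax\rangle+{\rm const}$ on $\R^N$, with
$A=\alpha I+(1-\alpha)\mathbf 1\mathbf 1^{\top}$. The translate of $\pi$ by $m$
has entropy $\frac12\langle m,Am\rangle$, and an update acts on $m$ as a
Gauss-Seidel step. The successively computed coordinates satisfy
$z_t=-(1-\alpha)(z_{t-1}+\dots+z_{t-N+1})$. For $\alpha=0$ the characteristic
polynomial has the simple root $\omega=e^{2\pi\mathrm i/N}$. For small $\alpha$
this root moves to $\zeta=\omega-\alpha(\omega-1)/N+O(\alpha^2)$, and $\zeta^N$ is
an eigenvalue of the cycle. Hence no contraction factor can be smaller than
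$$
|\zeta|^{2N}\ =\ 1-2\alpha\big(1-\cos(2\pi/N)\big)+O(\alpha^2)\,.
$$
Here $\kappa\sim N/\alpha$. As $\alpha\to0$, the rates in a) and b) are thus
within the factors $4\pi^2$ and $2\pi^2$ of the true rate, for every $N$.
\end{remark}

% --------------------------------------------------------------------
\section{Conclusions}\label{sec:concl}

We have treated the systematic scan as a Kaczmarz method for \eqref{eq:system},
and bounded the residual at the end of a cycle by the entropy lost during that
cycle. This converts entropy inequalities for the random scan into contraction
estimates for every deterministic order. It gives $O(\log N)$ cycles for the
systems in Corollaries~\ref{cor:si}, \ref{cor:hardcore} and
\ref{cor:ising}~b),~c), and the sharp order of the contraction rate for strongly
log-concave densities.

The constants in the discrete results are large and have not been optimized. We do
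not know whether the exponent $3$ in Corollary~\ref{cor:ising}~a) is needed. Since
the method requires an inequality of the form \eqref{eq:control}, it does not
compare the mixing times of the two scans directly.

% --------------------------------------------------------------------
\end{document}
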